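\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\pos}{\operatorname{pos}}

\begin{document}

\title{Coloring even-hole-free graphs:\\ a local-to-global theorem and
  a polynomial time approximation scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We prove that for every $\eps>0$ there is a constant $C$ such that
  every even-hole-free graph $G$ satisfies
  $\chi(G)\le(1+\eps)\chi_f(H)+C$ for some induced subgraph $H$ that is
  a union of at most $C$ cliques. So the chromatic number of an
  even-hole-free graph is asymptotically equal to its fractional
  chromatic number, with an error term that does not depend on the
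  number of nodes. A consequence is a randomized polynomial time
  approximation scheme for coloring even-hole-free graphs. The best
  ratio in the literature was~2.
\end{abstract}

\section{Introduction}\label{sec:intro}

Graphs are finite and simple throughout.

A \emph{hole} is a chordless cycle with at least four nodes, and it is
\emph{even} if its number of nodes is even. A graph is
\emph{even-hole-free} if none of its induced subgraphs is an even hole.
We write $\omega(G)$ for the clique number of $G$ and $\chi(G)$ for its
chromatic number. A \emph{fractional coloring} gives non-negative
weights to the stable sets so that, for each node, the sets containing
it have total weight~1. The least total weight of a fractional coloring
is the \emph{fractional chromatic number} $\chi_f(G)$. We have
$\omega(G)\le\chi_f(G)\le\chi(G)$.

\medskip

Even-hole-free graphs contain no thetas and no prisms, two of the four
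Truemper configurations. Together with perfect graphs, they are a main
reason for studying classes defined by excluding such configurations.
Diot, Radovanovi\'c, Trotignon and Vu\v skovi\'c~\cite{drtv} began a
systematic study of these classes, with the aim of turning structure
into algorithms. This succeeds when thetas and wheels are both excluded:
such graphs can be colored optimally in polynomial time~\cite{rtv3}.
Even-hole-free graphs do contain wheels. Wheels lead to star cutsets,
and the known decomposition theorems have not given a coloring
algorithm for the whole class. Finding one is a long-standing problem,
see the survey~\cite{survey}.

Table~\ref{t:t} lists what polynomial time coloring algorithms achieve.
Optimal colorings are known in several subclasses. For the whole class,
the guarantee comes from a theorem of Chudnovsky and Seymour~\cite{cs},
which implies $\chi\le 2\omega-1$. To the best of our knowledge, no
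ratio below~2 has been published, either for approximating $\chi$ or for
bounding $\chi$ in terms of~$\chi_f$.

\begin{table}[ht]
\centering
\begin{tabular}{lcl}
Even-hole-free graphs & Ratio & Reference\\ \hline
with no diamond & 1 & \cite{kmv}\\
with no cap & 1 & \cite{cdhv}\\
with no pan & 1 & \cite{cch}\\
with bounded clique number & 1 & \cite{cghls}\\
all & 2 & \cite{cs,hs}\\
all & $1+\eps$ & Theorem~\ref{th:ptas}
\end{tabular}
\caption{Coloring in polynomial time\label{t:t}}
\end{table}

In this paper we bring both ratios down to $1+\eps$. Kahn~\cite{kahn}
proved that $\chi=(1+o(1))\chi_f$ for line graphs of multigraphs, and we
obtain the same conclusion for even-hole-free graphs. We also show that
the reason for a large chromatic number can always be found in a bounded
number of cliques. We do not decide the complexity of computing $\chi$
exactly, and our constants are very large.

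\medskip

The proof decomposes a graph into layers rather than along cutsets.
Within a bounded number of consecutive layers, the graph grows
polynomially. When one layer is removed, every ball of bounded radius
after it attaches to the layers before it almost along a clique. So such
a ball can be colored almost optimally, whatever was done earlier. Each
color uses this by skipping its own randomly chosen layers. Since all
random choices are local, the Lov\'asz Local Lemma applies, and the size
of the graph disappears from the bound.

Several ingredients are borrowed. Skipping layers is Baker's shifting
technique~\cite{baker}, and grouping nodes by their position in an order
is in the spirit of linear grouping for bin packing~\cite{fl}.
Lemma~\ref{l:sep} uses the recursion of Lipton and Tarjan~\cite{lt}, and
Lemma~\ref{l:ls} is a form of the random partition of Linial and
Saks~\cite{ls}. The construction of the layers is inspired by closure
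arguments for sparse graphs~\cite{drange}. The fact that two color
classes induce a forest was exploited by Markossian, Gasparian and
Reed~\cite{mgr}.

Section~\ref{sec:mr} states the results and the theorems that we rely
on. Section~\ref{sec:pl} collects lemmas. Section~\ref{sec:layers}
builds the layers, and Section~\ref{sec:few} studies graphs made of few
cliques. The main theorem is proved in Section~\ref{sec:color}, and the
algorithm is described in Section~\ref{sec:algo}.

\section{Main results}\label{sec:mr}

For a set $X$ of nodes, $N(X)$ is the set of nodes outside $X$ with a
neighbor in $X$, and $N[X]=X\cup N(X)$. Two sets are
\emph{anticomplete} if they are disjoint and no edge joins them. A
\emph{ball} of radius $x$ in a graph is the set of nodes at distance at
most $x$, in that graph, from one node, its \emph{center}. A
\emph{blow-up} of $G$ is obtained by replacing each node by a possibly
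empty clique of copies, copies of distinct nodes being adjacent exactly
when the nodes are. No hole contains two copies of a node, so blow-ups
of even-hole-free graphs are even-hole-free.

We use two theorems on even-hole-free graphs.

\begin{theorem}[Chudnovsky and Seymour \cite{cs}]\label{th:cs}
  Every non-empty even-hole-free graph has a node whose neighborhood is
  the union of two cliques.
\end{theorem}

Hence the nodes of an even-hole-free graph $G$ can be ordered so that
each has at most $2\omega(G)-2$ earlier neighbors. We call this a
\emph{degeneracy order}.

\begin{theorem}[Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl
  \cite{cghls}]\label{th:cghls}
  \leavevmode
  \begin{enumerate}
  \item[(i)] There is an integer $d$ such that every even-hole-free
    graph $G$ on $n$ nodes has a set $Y$ of at most $d$ nodes for which
    each component of $G\sm N[Y]$ has at most $n/2$ nodes.
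  \item[(ii)] For every fixed $t$, even-hole-free graphs with clique
    number at most $t$ can be colored optimally in polynomial time.
  \end{enumerate}
\end{theorem}

Let $\chi_f^C(G)$ be the maximum of $\chi_f(G[X])$ over all sets $X$
that are unions of at most $C$ cliques. Our main theorem is the
following. It is proved in Section~\ref{sec:color}.

\begin{theorem}\label{th:main}
  For every $\eps>0$ there is an integer $C$ such that every
  even-hole-free graph $G$ satisfies
  \[ \chi(G)\ \le\ (1+\eps)\,\chi_f^C(G)+C\ \le\ (1+\eps)\,\chi_f(G)+C. \]
\end{theorem}

The next theorem is proved in Section~\ref{sec:algo}.

\begin{theorem}\label{th:ptas}
  For every fixed $\eps>0$, there is a randomized algorithm that runs in
  expected polynomial time and, given an even-hole-free graph $G$,
  always outputs a proper coloring with at most $(1+\eps)\chi(G)$
  colors.
\end{theorem}

Theorem~\ref{th:main} has two further consequences. The first is an
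approximate description of the \emph{stable set polytope}
$\mathrm{STAB}(G)$, the convex hull of the incidence vectors of the
stable sets of $G$.

\begin{corollary}
  Let $\eps$ and $C$ be as in Theorem~\ref{th:main}, let $G$ be
  even-hole-free, and let $x$ be a non-negative rational vector indexed
  by $V(G)$. If the restriction of $x$ to $X$ is in
  $\mathrm{STAB}(G[X])$ for every union $X$ of at most $C$ cliques, then
  $x/(1+\eps)\in\mathrm{STAB}(G)$.
\end{corollary}

\begin{proof}
  For an integer $t\ge1$ with $tx$ integral, blow up each node $v$ into
  $tx_v$ copies. The resulting graph has $\chi_f^C\le t$, so it has a
  coloring with at most $(1+\eps)t+C$ colors. Hence
  $tx/((1+\eps)t+C)\in\mathrm{STAB}(G)$. Let $t$ tend to infinity.
\end{proof}

The second says that finding the best asymptotic bound on $\chi$ in
terms of $\omega$ is a purely fractional problem.

\begin{corollary}
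  Let $f(t)$ be the largest chromatic number of an even-hole-free graph
  with clique number at most $t$. Then $f(t)/t$ converges to the
  supremum of $\chi_f(G)/\omega(G)$ over all non-empty even-hole-free
  graphs $G$.
\end{corollary}

\begin{proof}
  The upper bound follows from Theorem~\ref{th:main}. For the lower
  bound, blowing up each node of $G$ into $\lfloor t/\omega(G)\rfloor$
  copies shows that $f(t)\ge\lfloor t/\omega(G)\rfloor\chi_f(G)$.
\end{proof}

\section{Preliminary lemmas}\label{sec:pl}

In this section and the next two, $G$ is an even-hole-free graph and
$\omega$ is a positive integer with $\omega\ge\omega(G)$. We often use
that \emph{every bipartite induced subgraph of $G$ is a forest}, since a
shortest cycle in it would be an even hole.

\begin{lemma}\label{l:sep}
  There is an absolute constant $c_1\ge1$ such that for every $t\ge1$,
  one can delete at most $c_1|V(G)|/\sqrt t$ nodes of $G$ so that each
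  remaining component has at most $t\omega$ nodes.
\end{lemma}

\begin{proof}
  Consider a component with $h>t\omega$ nodes. It has at most
  $2\omega h$ edges, so at most $4\sqrt{\omega h}$ of its nodes have
  degree more than $\sqrt{\omega h}$. Delete them, and then delete the
  set $N[Y]$ given by Theorem~\ref{th:cghls}(i) in what is left. We have
  deleted at most $(2d+4)\sqrt{\omega h}$ nodes, and the new components
  have at most $h/2$ nodes. Charge $(2d+4)\sqrt{\omega/h}$ to each of
  the $h$ nodes, and repeat. The charges to one node are bounded by a
  geometric series whose sum is at most $4(2d+4)/\sqrt t$.
\end{proof}

\begin{lemma}\label{l:stable}
  Let $I$ be a stable set, and let $P_1,\dots,P_m$ be pairwise
  anticomplete connected sets disjoint from $I$, each with at least two
  neighbors in $I$. Then $m\le 3|I|$.
\end{lemma}

\begin{proof}
  We may assume that each $P_i$ is minimal. Then it is a single node, or
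  a chordless path such that each end has one neighbor in $I$ and no
  other edge joins it to $I$.

  The paths with an odd number of nodes, together with $I$, induce a
  bipartite graph, hence a forest. Adding them to $I$ one at a time
  decreases the number of components each time. So there are at most
  $|I|$ of them.

  Each of the other paths joins two nodes of $I$. Partition $I$ into two
  parts so that at least half of these paths join nodes in different
  parts. These paths and $I$ again induce a bipartite graph. So at most
  $2|I|$ paths have an even number of nodes.
\end{proof}

A set of nodes is \emph{$q$-loose} if it contains $q$ disjoint pairs of
non-adjacent nodes. A set that is not $q$-loose becomes a clique after
the removal of fewer than $2q$ nodes.

\begin{lemma}\label{l:link}
  Let $2\le q\le\omega$ and $H\subseteq V(G)$. Let $P_1,\dots,P_m$ be
  pairwise anticomplete connected sets such that each $N(P_i)\cap H$ is
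  $q$-loose. Then $m\le384\,\omega|H|/q^2$.
\end{lemma}

\begin{proof}
  Let $A_i\subseteq N(P_i)\cap H$ consist of $q$ disjoint non-adjacent
  pairs. Since $G$ has no hole of length~4, any two of these pairs are
  joined by a non-edge. So $A_i$ spans at least $\binom q2\ge q^2/4$
  non-edges. No $A_i$ meets any $P_j$, and we may assume that $H$ is the
  union of the $A_i$'s.

  Fix a degeneracy order. Select each node of $H$ independently with
  probability $p=1/(8\omega)$, and let $I$ be the set of selected nodes
  with no selected earlier neighbor. It is stable. For a non-edge $uv$
  of $A_i$, consider the event that $u$ and $v$ are selected, while no
  other node of $A_i$ and no earlier neighbor of $u$ or $v$ is. Its
  probability is at least $p^2(1-(2q+4\omega)p)\ge p^2/4$. For fixed $i$
  these events are disjoint, so $P_i$ has two neighbors in $I$ with
  probability at least $q^2p^2/16$. Taking expectations in
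  Lemma~\ref{l:stable} gives $mq^2p^2/16\le3p|H|$.
\end{proof}

Let $\Gamma$ be any graph with ordered nodes, let $0<p<1$, and let
$r\ge5$ be an integer. The \emph{random $(p,r)$-partition} of $\Gamma$
is defined as follows. Each node $z$ independently draws
$r_z\in\{0,\dots,r\}$, with $\Pr(r_z\ge j)=(1-p)^j$ for $0\le j\le r$.
Each node $x$ is \emph{assigned} to the first $z$ whose distance to $x$
is at most $r_z$.

\begin{lemma}\label{l:ls}
  Suppose that balls of radius $r+2$ in $\Gamma$ have at most $M$ nodes,
  where $M(1-p)^{r-3}\le p$. Then for each node $x$, with probability at
  least $1-5p$, all nodes at distance at most~2 from $x$ are assigned to
  the same node.
\end{lemma}

\begin{proof}
  Let $z$ be the first node whose distance $\delta$ to $x$ is at most
  $r_z+2$. The conclusion holds if $r_z\ge\delta+2$. Given $z$, and if
  $\delta\le r-2$, this has probability at least $(1-p)^4\ge1-4p$. If
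  $\delta\ge r-1$, then $r_z\ge r-3$ and $\delta\le r+2$. Such a node
  $z$ exists with probability at most $M(1-p)^{r-3}$.
\end{proof}

Finally, we state the Local Lemma in its algorithmic form.

\begin{theorem}[Moser and Tardos \cite{mt}]\label{th:lll}
  Consider finitely many events determined by independent random
  variables. Suppose that each has probability at most $\pi$ and shares
  variables with at most $\Delta\ge1$ others, where
  $e\pi(\Delta+1)\le1$. Then some outcome avoids all the events. It is
  found by repeatedly resampling the variables of an event that occurs,
  and the expected number of resamplings is at most the number of
  events.
\end{theorem}

\section{Layers}\label{sec:layers}

A \emph{layering} of $G$ is a partition of $V(G)$ into possibly empty
sets $L_i$, $i\in\mathbb Z$. Edges may join any two layers. We write
$L_{<i}$ and $L_{>i}$ for the unions of the layers before and after
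$L_i$. In this section we prove the following.

\begin{theorem}\label{th:layers}
  Let $w,\rho,q$ be positive integers and $0<\sigma\le1$, with
  $\max(3,\sigma\omega)\le q\le\omega$. Put
  $\Lambda=\lceil c_3\rho^3/\sigma^2\rceil$ and $D=(2\Lambda)^{w+2}$,
  where $c_3$ is an absolute constant. Then $G$ has a layering,
  computable in polynomial time, such that:
  \begin{enumerate}
  \item[(a)] for every integer $x\ge1$, every ball of radius $x$ in the
    graph induced by $w$ consecutive layers has at most $Dx^5\omega$
    nodes;
  \item[(b)] for every $i$ and every ball $B$ of radius $\rho$ in
    $G[L_{>i}]$, the set $N(B)\cap L_{<i}$ is not $q$-loose.
  \end{enumerate}
\end{theorem}

It will be important that $D$ is polynomial in $\rho$ when $w$ and
$\sigma$ are fixed. A \emph{bundle} of size $s$ and radius $x\ge1$ is a
list of $s$ paths, not necessarily distinct, that have the same first
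node and length at most $x$. Each of them has at most $2x$ nodes.

\begin{lemma}\label{l:bundle}
  There is an absolute constant $c_2\ge1$ with the following property.
  Consider $m$ bundles of size $s$ and radius $x$ such that each node
  lies on at most $2s$ of the $ms$ paths. Then one can choose at least
  $m/(c_2x^2\omega)$ bundles, and at least $3s/4$ paths in each, so that
  paths chosen in distinct bundles are anticomplete.
\end{lemma}

\begin{proof}
  Let $G'$ be the blow-up of $G$ with one copy of a node for each path
  through it. It has at most $2xsm$ nodes, and its clique number is at
  most $2s\omega$. By Lemma~\ref{l:sep} with $t=(16c_1x)^2$, we can
  delete at most $sm/8$ nodes of $G'$ so that each component has at most
  $2ts\omega$ nodes. A path \emph{survives} if none of its own copies is
  deleted. In at least $m/2$ bundles, at least $3s/4$ paths survive.

  The surviving paths of a bundle lie in one component, because copies
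  of their first node are adjacent. So a component contains at most
  $3t\omega$ of these bundles. Choose one in each component that
  contains any. This gives at least $m/(6t\omega)$ bundles. Distinct
  components correspond to anticomplete sets of $G$, since copies of
  equal or adjacent nodes are adjacent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:layers}]
  Take $c_3=4000c_2$, and let $n=|V(G)|\ge1$. Every node has a
  \emph{rank} and, for each $j\ge1$, a \emph{$j$-load}. All of them are
  initially~0 and never decrease. For $j\in\mathbb Z$, let $H_j$ be the
  current set of nodes of rank at least $j$. For $j\ge1$, there are two
  kinds of \emph{$j$-obstructions}, and each gives a bundle.
  \begin{itemize}
  \item Type $(a,x)$: a ball of radius $x$ in $G[H_{j-w}\sm H_j]$ with
    more than $s=Dx^5\omega$ nodes. The bundle consists of shortest
    paths in this ball from its center to $s$ distinct nodes.
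  \item Type $(b)$: a ball $B$ of radius $\rho$ in $G\sm H_j$ such that
    $N(B)\cap H_{j+1}$ contains $q$ disjoint non-adjacent pairs. Here
    $s=2q$. For each of the $2q$ nodes, the bundle has a shortest path
    in $B$ from the center to a neighbor of that node.
  \end{itemize}
  As long as some $j$-obstruction exists, we record its bundle, and each
  of its $s$ paths adds $1/s$ to the $j$-load of each of its nodes. Then
  every node with $j$-load at least~1 and rank less than $j$ receives
  rank $j$. In particular, the rank of the center increases.

  The bundle avoids $H_j$, so its nodes had $j$-load less than~1. Thus
  loads stay below~2, and Lemma~\ref{l:bundle} applies to the recorded
  bundles with a given $j$ and a given type. We now bound the total
  $j$-load at an arbitrary moment.

  Suppose that $m$ bundles of type $(a,x)$ were recorded for $j$.
  Lemma~\ref{l:bundle} gives at least $m/(c_2x^2\omega)$ disjoint sets,
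  each with at least $\frac34Dx^5\omega$ nodes of $H_{j-w}$. So
  $m\le\frac43c_2|H_{j-w}|/(Dx^3)$. Each such bundle adds at most $2x$
  to the total $j$-load. Summing over $x$, these types contribute at
  most $5c_2|H_{j-w}|/D$.

  Suppose that $m$ bundles of type $(b)$ were recorded for $j$. In each
  bundle chosen by Lemma~\ref{l:bundle}, at least $q/2$ pairs keep both
  of their paths. The nodes of these pairs are in $H_{j+1}$ and are not
  on the paths of their own bundle. Lemma~\ref{l:link}, applied with
  $\lceil q/2\rceil$, gives
  \[ \frac{m}{c_2\rho^2\omega}\le\frac{1536\,\omega|H_{j+1}|}{q^2}. \]
  So this type contributes at most $3072c_2\rho^3|H_{j+1}|/\sigma^2$.

  Every node of $H_j\sm H_{j+1}$ has $j$-load at least~1. Hence
  \[ |H_j|\le\Lambda|H_{j+1}|+\frac{\Lambda}{D}|H_{j-w}|
     \qquad\text{for } j\ge1. \]
  Let $\mu$ be the maximum of $(2\Lambda)^j|H_j|$ over $j\in\mathbb Z$.
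  If it were attained at some $j\ge1$, we would get
  $\mu\le\mu/2+\mu\Lambda(2\Lambda)^w/D<\mu$. So $\mu=n$, and all ranks
  are at most $\log_2n$. Therefore the process stops after at most
  $n\log_2n$ steps. An obstruction is found in polynomial time by
  breadth-first search and by computing matchings in the complement
  of~$G$.

  At the end, let $L_i$ be the set of nodes of rank $-i$. Since there is
  no obstruction, (a) and (b) hold.
\end{proof}

\section{Unions of few cliques}\label{sec:few}

Let $A$ and $B$ be disjoint cliques of $G$. Since $G$ has no hole of
length~4, the neighborhoods in $B$ of the nodes of $A$ are nested. An
\emph{$(A,B)$-order} is an ordering of $A$ in which these neighborhoods
are non-increasing. Fix an $(A,B)$-order and a $(B,A)$-order, and write
$\pos$ for the position of a node in its order. Then:
\begin{equation}\label{e:mono}
  \text{if $a^*b^*$ is an edge, $\pos(a)\le\pos(a^*)$ and
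  $\pos(b)\le\pos(b^*)$, then $ab$ is an edge.}
\end{equation}
Here and below, $a,a^*\in A$ and $b,b^*\in B$. The pair $ab$ is
\emph{$g$-safe} if there is no edge $a^*b^*$ with
$\pos(a^*)\ge\pos(a)-g$ and $\pos(b^*)\ge\pos(b)-g$. So a $g$-safe pair
is non-adjacent, and it stays so when each node moves by at most $g$
positions.

Suppose that $V(G)$ is partitioned into cliques, and that an
$(A,B)$-order is fixed for every ordered pair of distinct parts. A set
is \emph{$g$-safe} if it has at most one node in each part and all its
pairs are $g$-safe.

\begin{lemma}\label{l:safe}
  For every integer $M\ge1$ and every $\sigma>0$, there is $\gamma>0$
  with the following property. If $G$ is partitioned into at most $M$
  cliques, with orders as above, and $g$ is an integer with
  $1\le g\le\gamma\omega$, then $G$ has a fractional coloring by
  $g$-safe sets of total weight at most $\chi_f(G)+\sigma\omega$.
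\end{lemma}

\begin{proof}
  We will choose $\beta>0$ and then $\gamma\le\beta$. Put
  $f=2\lceil\beta\omega\rceil$, so that $2g\le f\le4\beta\omega$. Fix an
  optimal fractional coloring. For a set $S$ of positive weight, let
  $T(S)$ be the graph on the parts met by $S$, in which two parts are
  adjacent if the two nodes of $S$ in them do not form an $f$-safe pair.

  \medskip\noindent(1) \emph{For every cycle $Z$ on the parts, the sets
  $S$ such that $T(S)$ contains $Z$ have total weight at most $6fM$.}
  \medskip

  Fix such a set $S$. For each edge $AB$ of $Z$, let $a\in A$ and
  $b\in B$ be the nodes of $S$. In the $(A,B)$-order, mark the nodes
  whose position differs from that of $a$ by less than $f$, and mark the
  first $f$ non-neighbors of $b$. Do the same in $B$, with the roles
  exchanged. At most $6fM$ nodes are marked. So if (1) fails, there is a
  set $S'$ with no marked node such that $T(S')$ contains $Z$.

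  Let $a',b'$ be the nodes of $S'$ on an edge $AB$ of $Z$. If
  $\pos(a')\le\pos(a)-f$ and $\pos(b')\le\pos(b)-f$, then $a'b'$ is an
  edge by~\eqref{e:mono}, because $ab$ is not $f$-safe. So up to
  symmetry $\pos(b')\ge\pos(b)+f$. Since $a'b'$ is not $f$-safe,
  \eqref{e:mono} gives a neighbor $a^*$ of $b$ with
  $\pos(a^*)\ge\pos(a')-f$. The neighbors of $b$ form an initial segment
  of $A$, and $a'$ is not among the first $f$ non-neighbors of $b$.
  Hence $a'b$ is an edge.

  If $Z$ has length $\ell$, then $S\cup S'$ has $2\ell$ nodes in the
  parts of $Z$. They span $\ell$ edges inside parts and at least $\ell$
  edges between parts. But $S\cup S'$ induces a forest, a contradiction.
  This proves~(1).

  \medskip
  Set aside the sets $S$ for which $T(S)$ is not a forest. By~(1), their
  weight is at most $6fM2^{M^2}$. Group the others according to $T(S)$
  and to the values $\lfloor2\pos(v)/f\rfloor$, for all nodes $v\in S$
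  and all orders containing $v$. The number of groups is at most some
  $\tau$ depending only on $M$ and $\beta$.

  Consider a group with forest $T$ and weight $\ell$. Let $\nu(v)\le1$
  be the weight of its sets containing $v$. A \emph{coupling} of some
  parts of $T$ is a weighting of their transversals in which each of
  their nodes $v$ gets total weight $\nu(v)$.

  \medskip\noindent(2) \emph{Every edge $AB$ of $T$ has a coupling in
  which the pairs that are not $g$-safe have total weight at most $4g$.}
  \medskip

  Divide $(0,\ell)$ into intervals of lengths $\nu(a)$, $a\in A$, by
  increasing position, and let $a(u)$ be the node whose interval
  contains $u$. Define $b(u)$ in the same way for $B$, by decreasing
  position. We ignore the finitely many endpoints.

  The sets of the group whose node in $A$ has position at most
  $\pos(a(u))$ weigh more than $u$. Those whose node in $B$ has position
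  at most $\pos(b(u))$ weigh more than $\ell-u$. So some stable set has
  both properties, and by~\eqref{e:mono}, $a(u)b(u)$ is not an edge.

  All intervals have length at most~1. So the position of $a(u+g+1)$
  exceeds that of $a(u)$ by at least $g$, and the position of $b(u-g-1)$
  exceeds that of $b(u)$ by at least $g$. By~\eqref{e:mono}, these two
  nodes form a $g$-safe pair whenever both are defined. Now couple
  $a(u)$ with $b(u-2g-2)$, reading arguments modulo $\ell$. Only the
  values $u\le2g+2\le4g$ can give a pair that is not $g$-safe. This
  proves~(2).

  \medskip
  Since $T$ is a forest, the couplings of~(2) extend to a coupling of
  all its parts: root each component, and sample the node of each part
  given the node of its parent. Replace the group by this coupling. Let
  $A,B$ be non-adjacent in $T$, and let $S$ be a set of the group. In a
  transversal of positive weight, the nodes in $A$ and $B$ are within
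  $f/2$ positions of those of $S$. The latter form an $f$-safe pair, so
  the former form a $g$-safe pair. Hence the transversals that are not
  $g$-safe have weight at most $4gM$. Set them aside too.

  Finally, replace each set that was set aside by its singletons. Every
  node is still covered with weight~1, and the total weight has grown by
  at most $M(24\beta M2^{M^2}+4\gamma M\tau)\,\omega$. This is at most
  $\sigma\omega$ for a suitable choice of $\beta$ and then of $\gamma$.
\end{proof}

\section{Coloring}\label{sec:color}

In this section we prove Theorem~\ref{th:main}. We may assume that
$\eps$ is rational and at most~1.

\subsection*{Constants}

Put
\[ \sigma=\frac{\eps}{10},\qquad p=\frac{\sigma}{100},\qquad
   R=\lceil1/p\rceil,\qquad \eta=\frac{p^2\sigma}{100R}. \]
For an integer $r\ge5$, let $D$ be given by Theorem~\ref{th:layers} with
$w=2R$ and $\rho=2r+1$, and let $M=\lceil D(2r+5)^5/\eta\rceil+1$. Since
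$M$ is bounded by a polynomial in $r$, we can fix $r$ so that
\begin{equation}\label{e:r}
  M(1-p)^{r-3}\le p.
\end{equation}
Let $\gamma\le\sigma/M^2$ be a rational given by Lemma~\ref{l:safe} for
$M$ and $\sigma$, and let $J=\lceil2/\gamma+1\rceil^{2RM^2}$. All these
numbers depend only on $\eps$.

Let $G$ be an even-hole-free graph and $\omega=\omega(G)$. We assume
that $\omega\ge\omega_0$, where $\omega_0$ is large enough in terms of
$\eps$. Put
\[ q=\lceil\sigma\omega\rceil,\qquad g=\lfloor\gamma\omega\rfloor,\qquad
   m=\Bigl\lfloor\frac{\eta\omega}{MJ}\Bigr\rfloor,\qquad
   m^+=\lceil(1+\sigma)m\rceil. \]
Then $2q\le3\sigma\omega$, $g\ge\gamma\omega/2$ and
$m^+\le(1+\frac54\sigma)m$.

\subsection*{Packs, sites and cells}

Take the layering of Theorem~\ref{th:layers}. The \emph{blocks} are the
sets $W_s=L_{sR+1}\cup\dots\cup L_{sR+R}$. We write $W_{<s}$ for the
union of the blocks before $W_s$, and $U_s=W_s\cup W_{s+1}$.

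In each layer, choose a maximal family of disjoint cliques of size
$\lceil\eta\omega\rceil$, called \emph{packs}. Two packs are adjacent if
an edge joins them. In the graph formed by the packs of $U_s$, a ball of
radius $r+2$ has fewer than $M$ packs. Indeed, its packs lie in a ball
of radius $2r+5$ of $G[U_s]$, to which Theorem~\ref{th:layers}(a)
applies.

Let $L_i$ be a layer of $W_s$, and let $\Gamma_i$ be the graph formed by
the packs in $U_s\cap L_{>i}$. A \emph{site} is a pair $(i,Z)$ where $Z$
is a pack of $\Gamma_i$. We attach three objects to it.
\begin{itemize}
\item The union $P$ of the packs at distance at most $r$ from $Z$ in
  $\Gamma_i$. It lies in a ball of radius $\rho$ of $G[L_{>i}]$.
\item A clique $K\subseteq N(P)\cap L_{<i}$ that misses fewer than $2q$
  nodes of this set. It exists by Theorem~\ref{th:layers}(b).
\item A \emph{family} of at most $M$ disjoint cliques: the packs in $P$,
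  the packs in $W_s\cap L_{<i}$ with a neighbor in $P$, and
  $K\cap W_{<s}$. We denote by $G(i,Z)$ the graph induced by their
  union.
\end{itemize}
Let $k$ be the maximum of $\omega$ and of the numbers $\chi_f(G(i,Z))$,
and let $\kappa=\lceil(1+9\sigma)k\rceil$. Then
\begin{equation}\label{e:kappa}
  (1+2\sigma)(k+5\sigma\omega)\ \le\ \kappa\ \le\ (1+\eps)\chi_f^M(G).
\end{equation}
We will color $G$ with the colors $1,\dots,\kappa$.

For every ordered pair $(A,B)$ of distinct cliques in the family of a
site, fix an $(A,B)$-order. A pack belongs to at most $2RM$ families, so
it receives at most $2RM^2$ orders. Call two nodes of a pack equivalent
if $\lfloor\pos/g\rfloor$ has the same value for them in each of these
orders. There are at most $J$ classes. Cut each class into \emph{cells}
of size $m$, leaving fewer than $m$ nodes. In every order, the positions
of two nodes of a cell differ by less than~$g$.

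A node in no cell is \emph{stray}. A pack has at most $\eta\omega/M$
stray nodes. A clique in $W_s$ meets fewer than $M$ packs, and in each
layer it has at most $\eta\omega$ nodes outside the packs. So it has at
most $2R\eta\omega$ stray nodes. By Theorem~\ref{th:cs}:
\begin{equation}\label{e:stray}
  \begin{minipage}{.8\textwidth}
    the stray nodes of a block can be ordered so that each has fewer
    than $4R\eta\omega$ earlier neighbors.
  \end{minipage}
\end{equation}

\subsection*{Extending a coloring}

An \emph{$s$-state} consists of a proper coloring of $W_{<s}$ and, for
each color $c$, a set $S_c$ of cells of $W_s$, such that:
\begin{enumerate}
\item[(S1)] the cells of $S_c$ are pairwise anticomplete and have no
  neighbor of color~$c$;
\item[(S2)] each cell of $W_s$ belongs to exactly $m^+$ sets $S_c$;
\item[(S3)] for each node of $W_s$, at least $p\sigma\omega/4$ colors
  appear on none of its neighbors.
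\end{enumerate}
The sets $S_c$ are a plan for coloring $W_s$, with a small surplus. The
next lemma shows that a site has a new plan with a larger surplus,
compatible with the part of the old plan before its skipped layer.

\begin{lemma}\label{l:site}
  Consider an $s$-state and a site $(i,Z)$, where $L_i$ is a layer of
  $W_s$. For each color $c$, there is a random set $T_c=T_c(i,Z)$ of
  cells of $P$ such that:
  \begin{enumerate}
  \item[(i)] the cells of $T_c$ are always pairwise anticomplete, have
    no neighbor of color $c$, and are anticomplete to the cells of $S_c$
    in $L_{<i}$;
  \item[(ii)] $\sum_c\Pr(X\in T_c)=(1+2\sigma)m$ for every cell
    $X\subseteq P$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  A \emph{border cell} is a cell in $W_s\cap L_{<i}$ with a neighbor in
  $P$. Let $A$ be the union of $N(P)\cap W_{<s}$ and of the border
  cells. Consider a pack $Q\subseteq P$ and a pack $Q'$ containing a
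  border cell. The neighbors of $Q$ form an initial segment of the
  $(Q',Q)$-order, and a cell meeting this segment extends at most $g$
  positions beyond it. So at most $M^2g$ nodes of $A$ are outside
  $N(P)$, and
  \[ |A\sm K|\le2q+M^2g\le4\sigma\omega. \]

  For each color $c$, let $I_c$ consist of the nodes of $A$ of color
  $c$, together with a uniformly random node from each border cell in
  $S_c$. By (S1), $I_c$ is stable. Give to each pair $(c,I)$ the weight
  $\Pr(I_c=I)$. The total weight is $\kappa$. By (S2), for each
  $u\in A$, the pairs with $u\in I$ weigh at most $1+2\sigma$. Call a
  pair \emph{good} if $I\subseteq K$, in which case $|I|\le1$.
  By~\eqref{e:kappa}, the good pairs weigh at least
  \[ \kappa-(1+2\sigma)4\sigma\omega\ \ge\ (1+2\sigma)(k+\sigma\omega). \]

  Take a fractional coloring of $G(i,Z)$ by $g$-safe sets as in
  Lemma~\ref{l:safe}, and multiply its weights by $1+2\sigma$. Its total
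  weight is now at most that of the good pairs. We match all its weight
  to good pairs, splitting weights when needed. First, for each
  $u\in A\cap K$, match all the weight of the pairs $(c,\{u\})$ to sets
  containing $u$. This is possible because $u$ is a node of $G(i,Z)$, so
  these sets weigh $1+2\sigma$, and because no stable set has two nodes
  in $K$. Then match the remaining weight of the sets to pairs
  $(c,\emptyset)$.

  To draw $T_c$, draw a point at random from the unit of weight carried
  by the pairs with color $c$. If it is matched to a set $S$, let $T_c$
  consist of the cells of $P$ that meet $S$. Otherwise let
  $T_c=\emptyset$. A cell is a clique of $m$ nodes, so (ii) holds.

  Suppose that $S$ is matched to $(c,I)$. Since $S$ is $g$-safe, the
  cells that meet $S$ are pairwise anticomplete, and they are
  anticomplete to $S\cap W_{<s}$. If $I=\emptyset$, then $N(P)$ has no
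  node of color $c$ and $S_c$ has no border cell. If $I=\{u\}$, then
  there is exactly one such node or cell, and it is $u$ or the cell of
  $u$. Since $u\in S$, (i) holds in both cases.
\end{proof}

\begin{lemma}\label{l:step}
  If there is an $s$-state, then there is an $(s+1)$-state.
\end{lemma}

\begin{proof}
  Write $U=U_s$. We perform the following experiment independently for
  each color $c$. Draw a random $(p,\omega)$-partition of $G[U]$. By
  Theorem~\ref{th:layers}(a), and since $\omega$ is large,
  Lemma~\ref{l:ls} applies to it. In addition, each $z\in U$
  independently makes the following independent choices.
  \begin{itemize}
  \item It is \emph{reserved} with probability $p$, \emph{idle} with
    probability $p$, and \emph{active} otherwise.
  \item It picks one of the $R$ layers $L_i$ of $W_s$ uniformly. It then
    draws a random $(p,r)$-partition of $\Gamma_i$, and a set $T_c(i,Z)$
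    for every pack $Z$ of $\Gamma_i$. By~\eqref{e:r}, Lemma~\ref{l:ls}
    applies to this partition too.
  \end{itemize}
  The node $z$ \emph{offers} two kinds of cells. It offers the cells of
  $S_c$ in $L_{<i}$. It also offers each cell of $T_c(i,Z)$ whose pack
  is assigned to $Z$ together with all its neighbors in $\Gamma_i$. By
  (S1) and Lemma~\ref{l:site}(i), the cells offered by $z$ are pairwise
  anticomplete and have no neighbor of color $c$.

  Let $S'_c$ be the set of cells $X\subseteq U$ such that all nodes of
  $N[X]\cap U$ are assigned to one active node that offers $X$. Two
  adjacent cells of $S'_c$ would be offered by the same node. So the
  cells of $S'_c$ are pairwise anticomplete, and they have no neighbor
  of color $c$.

  Let $n(X)$ be the number of colors $c$ with $X\in S'_c$. For each
  color, $N[X]\cap U$ is assigned to a single active node with
  probability at least $1-7p$, independently of the offers. Given the
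  layer $L_i$ picked, the probabilities that $X$ is offered sum over the
  colors to $m^+$ if $X\subseteq L_{<i}$. If $X\subseteq L_{>i}$, they
  sum to at least $(1-5p)(1+2\sigma)m$, by Lemmas~\ref{l:ls}
  and~\ref{l:site}(ii). A cell of $W_s$ lies in the layer picked with
  probability $1/R\le p$. Therefore
  \begin{align*}
    \mathbb E\,n(X)&\ge(1-13p)(1+\sigma)m\ge(1+\tfrac12\sigma)m
      &&\text{if }X\subseteq W_s,\\
    \mathbb E\,n(X)&\ge(1-12p)(1+2\sigma)m\ge(1+\tfrac32\sigma)m
      &&\text{if }X\subseteq W_{s+1}.
  \end{align*}

  For $v\in U$, let $F(v)$ be the set of colors that appear on no
  neighbor of $v$ in $W_{<s}$. If $v\in W_s$, then
  $|F(v)|\ge p\sigma\omega/4$ by (S3). If $v\in W_{s+1}$, then
  Theorem~\ref{th:layers}(b), applied to the first layer of $W_s$, shows
  that $v$ has at most $\omega+2q$ neighbors in $W_{<s}$. So
  $|F(v)|\ge\sigma\omega$. Let $F'(v)$ be the set of colors $c\in F(v)$
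  for which all of $N[v]\cap U$ is assigned to one node, this node being
  reserved if $v\in W_s$ and idle if $v\in W_{s+1}$. Then
  $\mathbb E\,|F'(v)|\ge p|F(v)|/2$.

  The bad events are the following:
  \begin{itemize}
  \item $n(X)<m$, for a cell $X$ of $W_s$;
  \item $n(X)<m^+$, for a cell $X$ of $W_{s+1}$;
  \item $|F'(v)|<p|F(v)|/4$, for a node $v\in U$.
  \end{itemize}
  Each says that a sum of independent indicators, one for each color,
  falls below its mean by a constant factor. Each mean is at least a
  constant times $\omega$. By Chernoff's bound, each event has
  probability at most $e^{-\xi\omega}$, where $\xi>0$ depends only on
  $\eps$.

  View all choices made by $z$ for color $c$, including $r_z$, as one
  random variable. An event depends only on the variables of the nodes
  at distance at most $\omega+2$ in $G[U]$ from $v$, or from a fixed
  node of $X$. By Theorem~\ref{th:layers}(a), it shares variables with
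  at most $2D(2\omega+4)^5\omega$ other events. Since $\omega$ is large,
  Theorem~\ref{th:lll} gives an outcome with no bad event.

  Now color the nodes of each cell $X$ of $W_s$ with $m$ distinct colors
  $c$ such that $X\in S'_c$. Give each stray node $v$ of $W_s$ a color
  from $F'(v)$, greedily. This is possible by~\eqref{e:stray}, since
  \[ |F'(v)|\ge p^2\sigma\omega/16>4R\eta\omega. \]
  If $c\in F'(v)$, then $v$ is assigned to a node that is not active for
  $c$, so no cell of $S'_c$ contains a neighbor of $v$. Hence the
  coloring of $W_{<s+1}$ is proper.

  For the new plan, take the cells of $S'_c$ in $W_{s+1}$, and remove
  each cell from some of these sets until it belongs to exactly $m^+$ of
  them. Then (S1) and (S2) hold. Finally, let $v\in W_{s+1}$ and
  $c\in F'(v)$. The neighbors of $v$ in $W_s$ are assigned to a node
  that is idle for $c$, so none of them received color $c$. Since
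  $|F'(v)|\ge p\sigma\omega/4$, (S3) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
  Suppose that $\omega(G)\ge\omega_0$. If $W_{<s+1}$ is empty, there is
  a trivial $s$-state. Applying Lemma~\ref{l:step} repeatedly, we color
  all of $G$ with $\kappa$ colors, and $\kappa\le(1+\eps)\chi_f^M(G)$
  by~\eqref{e:kappa}. If $\omega(G)<\omega_0$, then
  $\chi(G)\le2\omega_0$ by Theorem~\ref{th:cs}. So
  $C=\max(M,2\omega_0)$ works.
\end{proof}

\section{Algorithms}\label{sec:algo}

We now check that the proof can be carried out in polynomial time.

\begin{lemma}\label{l:clique}
  A degeneracy order and a maximum clique of an even-hole-free graph can
  be found in polynomial time.
\end{lemma}

\begin{proof}
  Repeatedly delete a node whose neighborhood in the current graph
  induces the complement of a bipartite graph. It exists by
  Theorem~\ref{th:cs}. The reverse of the order of deletion is a
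  degeneracy order. A largest clique containing the deleted node is
  found by bipartite matching.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ptas}]
  We use the constants of Section~\ref{sec:color}, and let $n=|V(G)|$.
  Compute $\omega(G)$ by Lemma~\ref{l:clique}. If it is less than
  $\omega_0$, color $G$ optimally by Theorem~\ref{th:cghls}(ii).

  Otherwise, compute the layering by Theorem~\ref{th:layers} and the
  packs by Lemma~\ref{l:clique}. The clique $K$ of a site is obtained by
  deleting a maximal family of disjoint non-adjacent pairs. The orders
  and the cells are obtained by sorting. There are at most $2Rn$ sites.
  Each graph $G(i,Z)$ is a union of at most $M$ cliques, so it has at
  most $(n+1)^M$ stable sets. Hence linear programming gives
  $\chi_f(G(i,Z))$, and a fractional coloring of $G(i,Z)$ by $g$-safe
  sets of least total weight, in polynomial time. In particular we
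  obtain $\kappa$, which is $O(n)$.

  Then process the blocks in order. For a given state, the distributions
  in Lemma~\ref{l:site} are computed by matching weights greedily. Only
  the good pairs need to be listed, and there are at most $\kappa(n+1)$
  of them. All probabilities are rationals of polynomial size. So each
  random variable in Lemma~\ref{l:step} can be sampled in expected
  polynomial time, and each of the at most $2n$ bad events can be tested
  in polynomial time. By Theorem~\ref{th:lll}, an outcome with no bad
  event is found in expected polynomial time. The rest of the step is
  greedy.

  At most $O(\log n)$ blocks have to be processed. The output is always
  a proper coloring, and by~\eqref{e:kappa} it uses at most
  $(1+\eps)\chi_f(G)\le(1+\eps)\chi(G)$ colors.
\end{proof}

\end{document}
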